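# Derivation of the Zakharov equations from collisionless kinetic theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Zakharov equations from the two-species Vlasov–Poisson system, as the electron-to-ion mass ratio tends to zero. At every fixed temperature ratio the limit is the Zakharov system with ion Landau damping. For cold ions it becomes Zakharov's classical system. The data are smooth local Maxwellians, and the limiting profiles need not be small or analytic. Convergence holds, with a rate, on every compact interval on which the limit is smooth. As a consequence, Langmuir collapse produces arbitrarily large amplification of the electric field in the Vlasov–Poisson system.

## 1. Introduction

### 1.1 The equations

Let $\varepsilon^2=m_e/m_i$ and $\theta=T_i/T_e$. We measure length in units of $\varepsilon^{-1}$ Debye lengths and time in units of $(\varepsilon\omega_{pe})^{-1}$. Electron velocities are measured by the electron thermal speed and ion velocities by the sound speed. On $\mathbb R^3_x\times\mathbb R^3_v$, the electron and ion distributions $f,g$ satisfy

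$$
\begin{gathered}
\partial_tf+v\cdot\nabla_xf-E\cdot\nabla_vf=0,\qquad 
\partial_tg+\varepsilon(v\cdot\nabla_xg+E\cdot\nabla_vg)=0,\\
\varepsilon^2\operatorname{div}E=\rho_g-\rho_f,\qquad E=\mathbb QE .
\end{gathered}\tag{VP}
$$

Here $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$, and $\rho_f,j_f,\Pi_f$ are the moments of $f$ against $1,v,v\otimes v$. Let $\mu_\theta$ be the centred Gaussian density with covariance $\theta I$, and let $\mu=\mu_1$.

Let $\Sigma$ be the space of functions $F$ with $\langle x\rangle\partial^\alpha F\in L^2$ for all $\alpha$. Fix a complex field $A_0=\mathbb QA_0$, a real function $n_0$ and a real field $\nu_0=\mathbb Q\nu_0$, all in $\Sigma$. Put $E_0=2\operatorname{Re}A_0$ and $U_0=2\operatorname{Im}A_0$. The initial data are

$$
\begin{aligned}
f(0)&=\big(1+\varepsilon^2(n_0-\operatorname{div}E_0)\big)\,\mu(v-\varepsilon U_0),\\
g(0)&=(1+\varepsilon^2n_0)\,\mu_\theta\big(v-\varepsilon^2(\nu_0-U_0)\big).
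\end{aligned}\tag{1.1}
$$

Thus $E(0)=E_0$. In the slow time $\tau=\varepsilon t$, the limit system for $\theta>0$ is

$$
\begin{gathered}
2i\partial_\tau A+3\Delta A=A+\mathbb Q(nA),\\
\partial_\tau G+v\cdot\nabla_xG=\nabla(n+|A|^2)\cdot\nabla\mu_\theta,\qquad (n,\nu)=\int(1,v)\,G\,dv,
\end{gathered}\tag{Z$_\theta$}
$$

with $A(0)=A_0$ and $G(0)=(n_0+\nu_0\cdot v/\theta)\mu_\theta$. For $\theta=0$ it is Zakharov's system [19], with data $(A_0,n_0,\nu_0)$:

$$
\begin{gathered}
2i\partial_\tau A+3\Delta A=A+\mathbb Q(nA),\\
\partial_\tau n+\operatorname{div}\nu=0,\qquad \partial_\tau\nu+\nabla(n+|A|^2)=0.
\end{gathered}\tag{Z$_0$}
$$

In this case $\partial_\tau^2n-\Delta n=\Delta|A|^2$. A solution is *smooth* if $A,n,\nu$ are continuous in time with values in every $H^m$.

### 1.2 Results

**Theorem 1 (kinetic derivation).** Let $\theta>0$, and let $(A,n)$ be a smooth solution of (Z$_\theta$) on $[0,T]$. For small $\varepsilon$, the solution $(f^\varepsilon,g^\varepsilon,E^\varepsilon)$ of (VP), (1.1) is smooth on $[0,T/\varepsilon]$. For every $l$, uniformly on this interval,

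$$
\Big\|E^\varepsilon(t)-2\operatorname{Re}\big(A(\varepsilon t)e^{-it/\varepsilon}\big)\Big\|_{L^2\cap W^{l,\infty}}
+\Big\|\frac{\rho_{g^\varepsilon}(t)-1}{\varepsilon^2}-n(\varepsilon t)\Big\|_{L^2\cap W^{l,\infty}}\le C\varepsilon^{1/2}.\tag{1.2}
$$

Moreover $\varepsilon^{-2}E^\varepsilon(\tau/\varepsilon,x)\to-\nabla(n+|A|^2)$ in $\mathcal D'((0,T)\times\mathbb R^3)$.

The last assertion is the linearized Boltzmann relation with its ponderomotive correction, obtained here without collisions.

**Theorem 2 (cold ions).** Let $(A^0,n^0)$ be a smooth solution of (Z$_0$) on $[0,T]$. For small $\theta$, the system (Z$_\theta$) has a smooth solution on $[0,T]$, within $O(\theta^{1/2})$ of $(A^0,n^0)$ in every $H^m$. Hence (1.2) holds for $(A^0,n^0)$ with right side $C\theta^{1/2}+C_\theta\varepsilon^{1/2}$.

**Theorem 3 (collapse).** Suppose that $n_0$ is radial, that $A_0$ and $\nu_0$ are gradients of radial functions, and that

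$$H=\int 3|\nabla A_0|^2+n_0|A_0|^2+\tfrac12n_0^2+\tfrac12|\nu_0|^2<0 .$$

Then the solution of (Z$_0$) has a finite lifespan $T_*$, and $\|A\|_\infty$ is unbounded on $[0,T_*)$. For every $M$ there are $T<T_*$ and $\theta_0>0$ such that

$$\sup_{t\le T/\varepsilon}\|E^\varepsilon(t)\|_\infty\ge M\qquad\text{for }0<\theta\le\theta_0,\quad 0<\varepsilon\le\varepsilon_0(\theta,M).$$

The initial field $E_0$ is fixed throughout Theorem 3. The hypothesis holds, for example, if $n_0=-|A_0|^2$, $\nu_0=0$ and $\int|A_0|^4>6\int|\nabla A_0|^2$.

These results are electrostatic, and we do not treat Vlasov–Maxwell. The constants in Theorem 1 depend on $\theta$, so (Z$_0$) is reached in the order $m_e/m_i\ll T_i/T_e\ll1$.

### 1.3 Earlier work

Zakharov's derivation [19] is formal. Texier [17] justified the vector Zakharov system from the two-fluid Euler–Maxwell equations. Limits from Klein–Gordon–wave systems were proved in [4, 14].

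A barotropic fluid model puts the same pressure coefficient in the Langmuir wave and in the sound wave. In a collisionless plasma these coefficients are $3$ and $1$. The fluid model also omits Landau damping. Theorem 1 produces both coefficients and the ion damping.

On the kinetic side, the following results are the closest.

- Quasineutral limits for electrons are known on times $t=O(1)$. They cover analytic data [6], nearly monokinetic data [3, 13], and one-dimensional data near stable profiles [8]. The Zakharov dynamics take place on times $1/\varepsilon$.
- The Sobolev theory of [10] and the long-wave limits of [7] impose a Boltzmann law on the electrons, which removes Langmuir waves. The derivations of that law in [2, 5] use collisions.
- The unscreened Landau damping theorem [11] concerns one species and small perturbations of the Poisson equilibrium.

To my knowledge, no rigorous derivation of the Zakharov system from a kinetic equation was known.

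For the scalar Zakharov system in $\mathbb R^3$, Merle [15] proved blow-up in finite or infinite time. Finite-time blow-up was recently proved by Yin [18] and Liu [12]. The first assertion of Theorem 3 is a direct adaptation of Liu's argument. Its transfer to (VP) is new.

### 1.4 Method

There are two main difficulties. First, each velocity derivative of $f$ can cost $1/\varepsilon$, and slow electrons can be trapped. We therefore do not expand $f$. We solve both Vlasov equations exactly in a trial field, prove a closure relation for the electron pressure, and correct the field by iteration (§§3–4).

Second, the energy estimate contains a coupling of size one between the ion density and the field. This is the kinetic form of the non-transparent interaction found in [17]. We show that the ion density error is smaller than the energy norm by a factor $\varepsilon\log(1/\varepsilon)$. The key point is that the relative entropy controls the field in a negative space-time Sobolev norm, with a gain of $\varepsilon$. The resulting stability estimate loses only a fixed power of $\varepsilon$, which the accuracy of the approximation absorbs (§5).

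We use relative entropy in the spirit of [3, 8] and the straightening of characteristics of [1, 9]. The change of variables in §3 is the oscillation-centre transformation of plasma physics.

## 2. Preliminaries

Put $J=[0,T/\varepsilon]$ and $L=\log(1/\varepsilon)$. We write $F=O_\infty(\delta)$ or $F=O_2(\delta)$ if, respectively,

$$\sup_J\|F\|_{H^m}\le C_m\delta\qquad\text{or}\qquad\Big(\varepsilon\int_J\|F\|_{H^m}^2dt\Big)^{1/2}\le C_m\delta$$

for every $m$ and all sufficiently small $\varepsilon$.

In §§2–4 the unknowns may depend smoothly on a parameter $p$ in an interval, while the initial data do not. *The $O$ notation then includes all $p$-derivatives, uniformly in $p$.* This will turn bounds into Lipschitz estimates.

Hats denote the Laplace–Fourier transform in $(t,x)$, with dual variables $(\lambda,k)$. Functions on $[0,t_1]$ are extended by zero. A multiplier that is bounded and holomorphic in $\operatorname{Re}\lambda>\gamma$ defines a causal operator, bounded on $L^2(e^{-2\gamma t}dt;H^m)$.

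### 2.1 The limit system

We also need the forced system, with the same initial data:

$$
\begin{gathered}
2i\partial_\tau B+3\Delta B=B+\mathbb Q(\tilde nB)-S',\\
\partial_\tau\tilde G+v\cdot\nabla_x\tilde G=\big(\nabla(\tilde n+|B|^2)-S\big)\cdot\nabla\mu_\theta,\qquad \tilde n=\int\tilde G\,dv .
\end{gathered}\tag{2.1}
$$

**Lemma 4.** For $\theta\ge0$, the system (Z$_\theta$) has a unique maximal smooth solution. It continues as long as $\|A\|_{H^4}+\|(n,\nu)\|_{H^3}$ is bounded. Under the hypotheses of Theorem 1:

(a) $A,n,\partial_\tau A,\partial_\tau n$ are bounded in $\Sigma$.

(b) If $S,S'=O_2(\delta)$ with $\delta\le\varepsilon^{1/4}$, then (2.1) has a solution on $[0,T]$. It satisfies $(B-A,\tilde n-n)=O_\infty(\delta)$ and $\partial_\tau(B,\tilde n)=O_2(1)$.

**Proof of Lemma 4 and Theorem 2.** Consider the linear ion equation with right side $(\nabla n+F)\cdot\nabla\mu_\theta$, for given $F$. At each Fourier mode it is a uniquely solvable Volterra equation for $n$. It satisfies

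$$\frac12\frac d{d\tau}\Big(\theta\iint\frac{G^2}{\mu_\theta}+\int n^2\Big)=-\int\nu\cdot F,\qquad |\nu|^2\le\theta\int\frac{G^2}{\mu_\theta}\,dv .$$

The same holds for $x$-derivatives. Hence, uniformly in $\theta$, and also for $\theta=0$,

$$\|(n,\nu)(\tau)\|_{H^m}\lesssim\|(n_0,\nu_0)\|_{H^m}+\int_0^\tau\|F\|_{H^m}.$$

Next suppose that $2i\partial_\tau B+(3\Delta-1)B=F-S'$. Following the idea of Ozawa and Tsutsumi [16], integrate the $F$ term of Duhamel's formula by parts in time. This gives

$$\|B(\tau)\|_{H^{m+1}}\lesssim\|B(0)\|_{H^{m+1}}+\|F(0)\|_{H^{m-1}}+\int_0^\tau\big(\|\partial_\tau F\|_{H^{m-1}}+\|S'\|_{H^{m+1}}\big).$$

Take $F=\mathbb Q(nB)$, and use $\partial_\tau n=-\operatorname{div}\nu$ and the equation for $\partial_\tau B$. For $m\ge3$, the two estimates close without loss of derivatives in the norm $\|B\|_{H^{m+1}}+\|(n,\nu)\|_{H^m}$. So do the estimates for differences and for $p$-derivatives.

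Picard iteration for $B\in C_\tau H^{m+1}\cap H^1_\tau H^{m-1}$ gives local existence. Tame product estimates and Gronwall's inequality give the continuation criterion and stability under small sources, uniformly in $\theta$. This proves (b).

For Theorem 2, solve the linear ion equation with $F=\nabla|A^0|^2$. Its moments solve the acoustic equations in (Z$_0$) up to the error $\operatorname{div}\Pi_G$. Since $|\Pi_G|\lesssim\theta(\int G^2/\mu_\theta\,dv)^{1/2}$, this error is $O(\theta^{1/2})$ in every $H^m$. Thus $(A^0,G)$ solves (Z$_\theta$) up to a source of size $O(\theta^{1/2})$, and the uniform stability applies.

For (a), commute the equations with $x_j$. The operator $\mathbb Q$ is bounded on $L^2(\langle x\rangle^2dx)$, because the weight is in the Muckenhoupt class $A_2$. The commutators involve $\partial_jA$, $v_jG$ and $n\partial_j\mu_\theta$. These are already controlled; for $v_jG$, use Duhamel's formula for free transport. The energy estimates then give (a). ∎

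### 2.2 The dispersion function

For $\operatorname{Re}z\ge0$ put

$$K(z)=\int_0^\infty e^{-zs}se^{-s^2/2}\,ds,\qquad \Gamma(z)=\frac1{K(z)}-z^2 .$$

As multipliers, these are evaluated at $z=\lambda/|k|$. Also put

$$K_i=\theta^{-1}K\big(z/(\varepsilon\sqrt\theta)\big),\qquad D=\varepsilon^2|k|^2+K+K_i .$$

**Lemma 5.** We have

$$|K|\simeq\langle z\rangle^{-2},\qquad|\Gamma-1|\lesssim\min(1,|z|),\qquad|\Gamma-3|\lesssim\langle z\rangle^{-2}.$$

If $\varepsilon$ is small and $\operatorname{Re}\lambda\ge\varepsilon$, then $|K_i|\le C_\theta|D|$.

**Proof.** We have $K(0)=1$. Integration by parts gives $K=z^{-2}-3z^{-4}+O(|z|^{-6})$. For $\operatorname{Re}z>0$,

$$K(z)=\frac1{\sqrt{2\pi}}\int_{\mathbb R}\frac{\xi^2e^{-\xi^2/2}}{z^2+\xi^2}\,d\xi .$$

Thus $\operatorname{Re}(zK)\ge0$, and $K(z)$ is real only for real $z$, where it is positive. On the boundary, $\operatorname{Im}K(iy)=-\sqrt{\pi/2}\,ye^{-y^2/2}$. So $K$ omits $(-\infty,0]$, and the first three bounds follow.

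The range of $\theta^{-1}K$ is bounded and has positive distance from $(-\infty,-1]$. Hence $|D|\gtrsim1$ for $|z|\le z_0$, if $z_0=z_0(\theta)$ is small.

For $|z|\ge z_0$ we have $|K_i|\lesssim\varepsilon^2|z|^{-2}$ and $|K|\ge c|z|^{-2}$. If $\varepsilon^2|\lambda|^2\le c/2$, then $|D|\gtrsim|z|^{-2}$. Otherwise, the inequality $\operatorname{Re}(zD)\ge\varepsilon^2|k|^2\operatorname{Re}z$ gives

$$|D|\ge\varepsilon^2|z|^{-2}|\lambda|\operatorname{Re}\lambda\gtrsim\varepsilon^2|z|^{-2}.\qquad∎$$

## 3. Particles in an oscillating field

Let $R=O_2(1)$ be a real gradient field. Define gradient fields $E$, $U$ and $u=\varepsilon U$ by

$$
\begin{gathered}
\varepsilon\partial_tE=U,\qquad\varepsilon\partial_tU=-E+\varepsilon^2R,\\
E(0)=E_0,\qquad u(0)=\mathbb Q(j_f-\varepsilon j_g)(0).
\end{gathered}\tag{3.1}
$$

By (1.1), $\varepsilon^{-2}(U(0)-U_0)$ is bounded in $\Sigma$. Also

$$\partial_\tau\big[\tfrac12e^{it/\varepsilon}(E+iU)\big]=\tfrac i2e^{it/\varepsilon}R,\tag{3.2}$$

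so $E,U=O_\infty(1)$.

Let $f,g$ solve the two Vlasov equations in this field, with data (1.1). Poisson's equation is not imposed. Put

$$n_e=\varepsilon^{-2}(\rho_f-1),\qquad n_i=\varepsilon^{-2}(\rho_g-1).$$

### 3.1 Characteristics

Fix $(t,x,w)$. Let $(X_s,V_s)$ be the electron characteristic with $X_t=x$ and $V_t=w+u(t,x)$. Write $\sigma=t-s\ge0$.

The velocity $W_s=V_s-u(s,X_s)$ satisfies

$$\dot W=-\varepsilon^2R-V\cdot\nabla u=-\varepsilon^2(R+V\cdot\nabla\partial_tE).$$

Integrating the last term by parts along the trajectory gives $W_s=w+\varepsilon^2\zeta_s$, where

$$\zeta_s=\big[V_r\cdot\nabla E(r,X_r)\big]_{r=s}^{r=t}+\int_s^t\big(R+E\cdot\nabla E-(V_r\cdot\nabla)^2E\big)(r,X_r)\,dr.\tag{3.3}$$

The deviations from free motion are

$$
\begin{aligned}
\tilde V_s&:=\varepsilon^{-1}(V_s-w)=U(s,X_s)+\varepsilon\zeta_s,\\
\tilde X_s&:=X_s-x+\sigma w=-\varepsilon\int_s^t\tilde V_r\,dr.
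\end{aligned}\tag{3.4}
$$

We write $\Phi\preceq\Psi$ for $|\Phi|\le Ce^{C|w|}\Psi$. Such factors will always be absorbed by Gaussians. The symbol $\partial$ denotes derivatives in $x$ or $p$.

For a function of $x$, put $F^*(x)=\sup_y\langle y\rangle^{-3}|F(x+y)|$. Then

$$
\begin{gathered}
F^*(x+y)\lesssim\langle y\rangle^3F^*(x),\qquad\|F^*\|_\infty\lesssim\|F^*\|_2,\\
\|\langle x\rangle^jF^*\|_2\lesssim\|\langle x\rangle^jF\|_{H^2}\quad(j=0,1).
\end{gathered}
$$

The last bound follows from Sobolev embedding on unit cubes.

Let $\mathfrak m(s,x)$ be the sum of the functions $(\partial^\alpha F)^*$ over $F=E,\ U,\ n_0,\ E_0,\ \varepsilon^{-2}(U(0)-U_0)$. Define $\mathfrak M$ in the same way, with $R$ added to the list. Each estimate uses only finitely many $\alpha$. Set

$$
\begin{gathered}
\mathfrak m_s=\mathfrak m(s,x-\sigma w),\qquad\mathfrak M_s=\mathfrak M(s,x-\sigma w),\\
I_j=\mathfrak m_t+\langle t\rangle^j\mathfrak m_0+\int_0^t\langle t-r\rangle^j\mathfrak M_r\,dr .
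\end{gathered}
$$

Pointwise, $I_j\lesssim\varepsilon^{-1-j}$.

**Lemma 6.** We have $\langle V_s\rangle\simeq\langle w\rangle$ and $|\tilde X_s|\lesssim\langle w\rangle^2$. For all $\alpha$ and $|\beta|=j$,

$$\partial^\alpha\partial_w^\beta(\tilde X_s,\tilde V_s)\preceq\langle\sigma\rangle^j,\tag{3.5}$$

$$\partial^\alpha\partial_w^\beta\zeta_s\preceq\mathfrak m_t+\langle\sigma\rangle^j\mathfrak m_s+\int_s^t\langle t-r\rangle^j\mathfrak M_r\,dr,\tag{3.6}$$

$$\partial^\alpha\partial_w^\beta\tilde V_s\preceq\langle\sigma\rangle^j\mathfrak m_s+\varepsilon I_j,\qquad\partial^\alpha\tilde X_s\preceq\varepsilon I_0.\tag{3.7}$$

**Proof.** We have $|\dot W|\le C\varepsilon\langle W\rangle+\varepsilon^2\|R\|_\infty$ and $\int_J\|R\|_{C^m}\lesssim\varepsilon^{-1}$. This gives $\langle V_s\rangle\simeq\langle w\rangle$. Then (3.3) and (3.4) give $|\tilde X_s|+|\tilde V_s|\lesssim\langle w\rangle^2$.

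Differentiate (3.3) and (3.4), and argue by induction on the order of the derivative. The quantity $y=\langle w\rangle|\partial^\alpha\partial_w^\beta\tilde X|+|\partial^\alpha\partial_w^\beta\tilde V|$ satisfies

$$y(s)\le C\varepsilon\langle w\rangle\int_s^t(1+\|R(r)\|_{C^1})\,y(r)\,dr+Ce^{C|w|}\langle\sigma\rangle^j .$$

Gronwall's inequality gives (3.5).

Since $|\tilde X_r|\lesssim\langle w\rangle^2$, a majorant at $X_r$ is at most $C\langle w\rangle^6$ times its value at $x-(t-r)w$. The chain rule in (3.3) and (3.4) now gives (3.6) and (3.7). ∎

Put $F(t,x,w)=f(t,x,w+u(t,x))$. Initially $F=\mu e^{\varepsilon^2h_{\rm in}}$, where $h_{\rm in}$ and its derivatives are $O(\langle w\rangle\mathfrak m(0,x))$. Since $F(t,x,w)=F(0,X_0,W_0)$, we have $F\lesssim e^{-c|w|^2}$ and

$$F=\mu e^{\varepsilon^2h},\qquad h=h_{\rm in}(X_0,W_0)-w\cdot\zeta_0-\tfrac12\varepsilon^2|\zeta_0|^2.\tag{3.8}$$

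In particular $\partial^\alpha h\preceq I_0$. This gives the crude bound $n_e=O_\infty(\varepsilon^{-1})$.

The ions are simpler. Along an ion characteristic ending at $(x,v)$,

$$\frac d{ds}\big(V+\varepsilon^2U(s,X)\big)=\varepsilon^3(R+V\cdot\nabla U).$$

The same Gronwall argument gives $\langle V_s\rangle\simeq\langle v\rangle$ and $g\lesssim e^{-c|v|^2}$. With $v$ in place of $w$, it also gives

$$\partial^\alpha\partial_v^\beta(V_s-v)\preceq\varepsilon^2,\qquad\partial^\alpha\partial_v^\beta\log(g/\mu_\theta)\preceq\varepsilon^2.\tag{3.9}$$

### 3.2 The electron pressure

From now on $L^2_w$ carries a weight $e^{-c|w|^2}$, with any fixed $c>0$. The change of variables $w\mapsto x-\sigma w$ gives the dispersive bound

$$\|\mathfrak M_s\|_{L^\infty_xL^2_w}\lesssim\langle\sigma\rangle^{-3/2}\|\mathfrak M(s)\|_2.\tag{3.10}$$

It holds for any sum or integral of starred functions.

**Proposition 7 (closure).**

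$$\varepsilon^{-2}\mathbb Q\operatorname{div}\Pi_f=\Gamma\nabla n_e+\mathbb Q\operatorname{div}(U\otimes U)+O_2(\varepsilon^{1/2}).$$

Thus $\Gamma$ acts as a frequency-dependent adiabatic index. It equals $1$ for slow waves and $3$ for fast ones.

**Proof.** Replace $(X_r,V_r)$ by $(x-(t-r)w,w)$ in $\zeta_0$. The result is

$$\zeta^\circ=\int_0^t(R+E\cdot\nabla E+w\cdot\nabla\partial_tE)(r,x-(t-r)w)\,dr .$$

Let $h^\circ=h_{\rm in}(x-tw,w)-w\cdot\zeta^\circ$. By (3.7), (3.8) and Taylor's formula,

$$\partial^\alpha(F-\mu-\varepsilon^2\mu h^\circ)\preceq\varepsilon^3\Big(I_0^2+\int_0^t\mathfrak M_r\mathfrak m_r\,dr\Big)e^{-c|w|^2}.\tag{3.11}$$

Here we used $\mu e^{a\varepsilon^2h}\le\max(\mu,F)$ for $0\le a\le1$. Since $|\partial^\alpha U|\le I_0$, the same bound holds for $\big((w+u)^{\otimes2}-w^{\otimes2}\big)(F-\mu)$.

Interpolate (3.10) with the trivial $L^2_xL^2_w$ bound. This gives

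$$\|\mathfrak M_s\|_{L^4_xL^2_w}\lesssim\langle\sigma\rangle^{-3/4}\|\mathfrak M(s)\|_2 .$$

The Hardy–Littlewood–Sobolev inequality in time yields

$$\|I_0\|_{L^4_{t,x}L^2_w}\lesssim\varepsilon^{-1/4}+\|\mathfrak M\|_{L^2_{t,x}}\lesssim\varepsilon^{-1/2}.$$

By (3.10) and Young's inequality, $\int_0^t\mathfrak M_r\mathfrak m_r\,dr$ has norm $O(\varepsilon^{-1/2})$ in $L^2_{t,x}L^1_w$. So the velocity moments of (3.11) are $O(\varepsilon^2)$ in $L^2_{t,x}$. Therefore, up to errors $O_2(\varepsilon^{5/2})$,

$$\rho_f-1=\varepsilon^2\rho_{\mu h^\circ},\qquad\Pi_f-I-u\otimes u=\varepsilon^2\Pi_{\mu h^\circ}.$$

The gradient of any moment of $\mu h_{\rm in}(x-tw,w)$ has $H^m$ norm $O(\langle t\rangle^{-1})$, by one integration by parts in $w$. It is therefore $O_2(\varepsilon^{1/2})$.

The rest of $\varepsilon^2\mu h^\circ$ has the same $\rho$ and $\Pi$ as $\phi=(\varepsilon^2\zeta^\circ-u)\cdot\nabla\mu$. This function satisfies

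$$(\partial_t+w\cdot\nabla_x)\phi=(E+\varepsilon^2E\cdot\nabla E)\cdot\nabla\mu,\qquad\phi(0)=-u(0)\cdot\nabla\mu .$$

Thus $(\lambda+ik\cdot w)\hat\phi=Y\cdot\nabla\mu$ for some $Y(\lambda,k)$. Solving gives $\hat\rho_\phi=|k|^{-2}K\,ik\cdot Y$. The first two moment equations give

$$k\cdot\hat\Pi_\phi k=ik\cdot Y-\lambda^2\hat\rho_\phi=|k|^2\Gamma\hat\rho_\phi .$$

Hence $\mathbb Q\operatorname{div}\Pi_\phi=\Gamma\nabla\rho_\phi$. Since $\Gamma$ is bounded, the proposition follows. ∎

## 4. Approximate solutions of arbitrary accuracy

Define the defects in the Poisson and Ampère equations by

$$P=\operatorname{div}E+n_e-n_i,\qquad\mathcal A=\partial_tE-\varepsilon^{-2}\mathbb Q(j_f-\varepsilon j_g).$$

Both vanish at $t=0$, and $\partial_tP=\operatorname{div}\mathcal A$.

**Proposition 8.** For every $N$ there is a choice of $R=O_2(1)$ such that, for small $\varepsilon$:

(i) $\|P(t)\|_2+\|\mathcal A(t)\|_2\le\varepsilon^N$ on $J$.

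(ii) $E-2\operatorname{Re}(Ae^{-it/\varepsilon})$ and $n_i-n$ are $O_\infty(\varepsilon^{1/2})$.

(iii) $\mathfrak M(t,x)\le a(x)+b(t,x)$, where $a,b$ are sums or integrals of starred functions and

$$\|\langle x\rangle a\|_2+\|b\|_{L^2(J\times\mathbb R^3)}\le C .$$

The constants in $R=O_2(1)$, in (ii) and in (iii) are independent of $N$. Only the threshold for $\varepsilon$ depends on $N$.

**Proof.** *Step 1: the trial field.* Let $S=O_2(\varepsilon^{1/4})$ be a real gradient field. Solve (2.1) with $S'=e^{it/\varepsilon}S$. Define real fields by $E_B+iU_B=2Be^{-it/\varepsilon}$, and set

$$R=S+3\Delta E_B-E_B-\nabla\tilde n-\mathbb Q\big[(\tilde n-\operatorname{div}E_B)E_B+\operatorname{div}(U_B\otimes U_B)\big].\tag{4.1}$$

Because $B$ is a gradient, this equals

$$R=S+R_0+2\operatorname{Re}\big(R_1e^{-it/\varepsilon}+R_2e^{-2it/\varepsilon}\big),\tag{4.2}$$

where

$$
\begin{gathered}
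R_0=-\nabla(\tilde n+|B|^2),\qquad R_1=3\Delta B-B-\mathbb Q(\tilde nB),\\
R_2=\mathbb Q[B\operatorname{div}B+\operatorname{div}(B\otimes B)].
\end{gathered}
$$

By Lemma 4, $R_j=O_\infty(1)$ and $\partial_\tau R_j=O_2(1)$.

We have $\partial_\tau B=\frac i2(R_1+e^{it/\varepsilon}S)$. Subtract this from (3.2). Every remaining term contains a factor $e^{ij\tau/\varepsilon^2}$ with $j\ne0$. One integration by parts gives

$$(E,U)=(E_B,U_B)+O_\infty(\varepsilon^2).\tag{4.3}$$

*Step 2: the ions.* The function $G_1=\varepsilon^{-2}\big(g(t,x,w-\varepsilon^2U)-\mu_\theta(w)\big)$ satisfies

$$\partial_\tau G_1+(w-\varepsilon^2U)\cdot\nabla_xG_1+\varepsilon^2\mathcal F\cdot\nabla_wG_1=-\mathcal F\cdot\nabla\mu_\theta,$$

where $\mathcal F=R+(w-\varepsilon^2U)\cdot\nabla U$. The flow preserves volume and obeys (3.9). Duhamel's formula therefore bounds all derivatives of $G_1$ in $L^2(e^{c|w|^2}dx\,dw)$.

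Initially $G_1-\tilde G=O(\varepsilon^2)$. Up to terms of size $O(\varepsilon^2)$ in $L^2_\tau$ of the same spaces,

$$(\partial_\tau+w\cdot\nabla_x)(G_1-\tilde G)=-\Big(2\operatorname{Re}\sum_{j=1,2}R_je^{-ij\tau/\varepsilon^2}+\varepsilon^2\partial_\tau(w\cdot\nabla E)\Big)\cdot\nabla\mu_\theta .$$

Integrating by parts in Duhamel's formula gives

$$n_i=\tilde n+O_\infty(\varepsilon^2),\qquad\operatorname{div}\Pi_g=O_\infty(\varepsilon^2).\tag{4.4}$$

*Step 3: the residual.* Define the real gradient field

$$\mathcal Z(S)=\partial_t\mathcal A-\Gamma\nabla P-\mathbb Q(PE).$$

The momentum equations for $f$ and $g$ give

$$\partial_t\mathcal A=R+\mathbb Q\big[n_eE+\varepsilon^{-2}\operatorname{div}\Pi_f+\rho_gE-\operatorname{div}\Pi_g\big].$$

Insert Proposition 7, (4.4) and $n_e=P+n_i-\operatorname{div}E$. We obtain

$$\mathcal Z(S)=R+E+\mathbb Q\big[(\tilde n-\operatorname{div}E)E+\operatorname{div}(U\otimes U)\big]+\Gamma(\nabla\tilde n-\Delta E)+O_2(\varepsilon^{1/2}).$$

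We evaluate the two terms containing $\Gamma$ by Plancherel's theorem on $\operatorname{Re}\lambda=0$.

The extension of $\tilde n$ by zero has variation $O(1)$ in time, in every $H^m$. So $\sup_\lambda|\lambda\hat{\tilde n}|$ is bounded in every polynomially weighted $L^2_k$. Lemma 5 gives

$$\int|k|^2|\Gamma-1|^2|\lambda|^{-2}\,|d\lambda|\lesssim|k| .$$

Hence $(\Gamma-1)\nabla\tilde n=O_2(\varepsilon^{1/2})$.

Next, (3.1) gives

$$\hat E=-\varepsilon\lambda\hat U+\varepsilon^2\hat R+\varepsilon\big(U(0)-e^{-\lambda T/\varepsilon}U(T/\varepsilon)\big),$$

where the endpoint values are transformed in $x$ only. Lemma 5 gives $|\lambda||\Gamma-3|\lesssim|k|$ and $\int|\Gamma-3|^2|d\lambda|\lesssim|k|$. Hence $(\Gamma-3)E=O_2(\varepsilon)$.

Comparing with (4.1) and using (4.3), we conclude that

$$\Phi(S):=S-\mathcal Z(S)=O_2(\varepsilon^{1/2}).\tag{4.5}$$

*Step 4: iteration.* Suppose that $S_a,S_b=O_2(\varepsilon^{1/2})$ and $S_b-S_a=O_2(\delta)$. Apply (4.5) to the family

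$$S_a+p\,\varepsilon^{1/4}\delta^{-1}(S_b-S_a),\qquad0\le p\le\delta\varepsilon^{-1/4}.$$

This family is $O_2(\varepsilon^{1/4})$, together with its $p$-derivatives. Integrating $\partial_p\Phi$ gives $\Phi(S_b)-\Phi(S_a)=O_2(\varepsilon^{1/4}\delta)$.

Set $S_0=0$ and $S_{j+1}=\Phi(S_j)$. For $j\ge1$ we get

$$S_j=S_1+O_2(\varepsilon^{3/4})=O_2(\varepsilon^{1/2}),\qquad\mathcal Z(S_j)=O_2(\varepsilon^{1/2+j/4}).\tag{4.6}$$

Choose $S=S_j$ with $\mathcal Z(S)=O_2(\varepsilon^{N+2})$.

*Step 5: the defects.* We have $(\partial_t^2-\Gamma\Delta)P=\operatorname{div}(PE+\mathcal Z)$ with zero data. Hence, on $J$,

$$P=|k|^{-2}K\operatorname{div}(PE+\mathcal Z).$$

The multipliers $K$ and $zK$ are bounded.

Suppose that $\nabla P=O_2(\delta)$ with $\delta\ge\varepsilon^{N+2}$. Since $\|P\|_\infty\lesssim\|\nabla P\|_{H^1}$, we get $PE,PU=O_2(\delta)$. It follows that $\partial_tP=O_2(\delta)$ and $P=O_\infty(\delta/\varepsilon)$. Now substitute

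$$PE=-\varepsilon\partial_t(PU)+\varepsilon U\partial_tP+\varepsilon^2RP .$$

Since $\lambda K=|k|zK$, this gives the improved bound $\nabla P=O_2(\varepsilon\delta+\varepsilon^{N+2})$.

Start from $\delta=\varepsilon^{-1}$. After finitely many steps $\nabla P=O_2(\varepsilon^{N+2})$. Then $\partial_tP$ and $\partial_t\mathcal A$ are $O_2(\varepsilon^{N+2})$, which proves (i).

Statement (ii) follows from Lemma 4(b), (4.3) and (4.4).

For (iii), note that up to $O_2(\varepsilon^{1/2})$ the fields $E,U,R$ are trigonometric polynomials in $t/\varepsilon$ with coefficients built from $(A,n)$. These coefficients and their $\tau$-derivatives are bounded in $\Sigma$, by Lemma 4(a). The inequality

$$F(\tau)^*\le F(0)^*+\int_0^T(\partial_\tau F)^*\,d\tau$$

provides $a$, and the remainders provide $b$. Independence of $N$ follows from the first part of (4.6). ∎

## 5. Stability and the proof of Theorem 1

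Let $(f,g,E)$ be given by Proposition 8. All constants in this section are independent of $N$.

### 5.1 Bounds for the approximate solution

Write $[\Phi]=\|\Phi\|_{L^\infty_xL^2_w}$, and set

$$
\begin{gathered}
\omega=|w|+\varepsilon,\qquad d(\sigma)=\varepsilon+\varepsilon^2L\sigma,\\
q=-\tilde X_s/\sigma,\qquad\Lambda=(\nabla_v\log f)(s,X_s,V_s).
\end{gathered}
$$

Thus $X_s=x-\sigma(w+q)$.

**Lemma 9.** Uniformly for $0\le s<t\le T/\varepsilon$:

(a) $[h]+[\nabla_xh]\lesssim1$, $\ [\nabla_wh]+[\nabla_w\nabla_xh]\lesssim L$, and $[\nabla_w^2h]\lesssim\varepsilon^{-1}$.

(b) $q\preceq\varepsilon$, $\ \sigma\partial_sq\preceq\varepsilon$, and $[\nabla_wq]+[\omega\nabla_w^2q]+[\sigma\partial_s\nabla_wq]\lesssim\varepsilon$.

(c) $\Lambda\preceq\omega$, and $[\Lambda+w]+[\nabla_w(\Lambda+w)]+[\sigma\partial_s\Lambda]\lesssim d(\sigma)$.

(d) There is $c_0>0$ such that $|\nabla_wq|\le\frac12$ whenever $|w|\le3L^{2/3}$ and $\sigma\le c_0/\varepsilon$.

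**Proof.** We first show that

$$[I_0]\lesssim1,\qquad[I_1]\lesssim\varepsilon^{-1/2},\qquad[\omega I_1]\lesssim L,\qquad[\omega I_2]\lesssim\varepsilon^{-1}.\tag{5.1}$$

The two endpoint terms in $I_j$ satisfy these bounds by (3.10). By (3.10) and Cauchy–Schwarz, the contributions of $b$ to $[I_0],[I_1],[I_2]$ are $O(1),O(L^{1/2}),O(\varepsilon^{-1})$. Those of $a$ are $O(1),O(\varepsilon^{-1/2}),O(\varepsilon^{-3/2})$.

The factor $|w|$ improves the contribution of $a$. Polar coordinates and Cauchy–Schwarz on each ray give

$$\Big\||w|\int_0^\infty r\,a(x-rw)\,dr\Big\|_{L^2_w}^2\lesssim\int_{S^2}\Big(\int_0^\infty r\,a(x-r\xi)\,dr\Big)^2d\xi\lesssim\|\langle\cdot\rangle a\|_2^2 .$$

Here we used that $\langle y\rangle^{-2}$ has integral at most $\pi$ on any line. For $I_2$, bound the extra factor of time by $C/\varepsilon$. This proves (5.1).

(a) By (3.6) and (3.8), for $|\beta|=j\le2$ and with $I_{-1}=0$,

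$$\partial_x^\alpha\partial_w^\beta h\preceq\langle t\rangle^j\mathfrak m_0+I_{j-1}+\omega I_j .$$

This gives (a). It also gives the pointwise bounds

$$\nabla_w\log F\preceq\omega,\qquad\nabla_x\log F\preceq\varepsilon\omega.\tag{5.2}$$

(b) Since $u=\varepsilon^2\partial_tE$, we have

$$\tilde X_s=-\varepsilon^2\Big(\big[E(r,X_r)\big]_{r=s}^{r=t}+\int_s^t\big(\zeta_r-V_r\cdot\nabla E(r,X_r)\big)dr\Big).$$

Consequently

$$\partial_x^\alpha\partial_w^\beta\tilde X_s\preceq\varepsilon^2\big(\langle\sigma\rangle^j+\langle\sigma\rangle I_j\big).\tag{5.3}$$

Use (5.3) for $\sigma\ge1$, and use (3.4) and (3.5) for $\sigma\le1$. In both cases $\partial_w^\beta q\preceq\varepsilon+\varepsilon^2I_j$ for $j\le2$. Also $\sigma\partial_sq=q-\varepsilon\tilde V_s$, and $[\nabla_w\tilde V_s]\lesssim1$ by (3.7). Now (5.1) gives (b).

(c) The map $(x,w)\mapsto(X_s,V_s)$ is symplectic, because $E$ and $u$ are gradients. In terms of the Poisson bracket in $(x,w)$, this gives

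$$\Lambda=\{X_s,\log F\},\qquad\partial_s\Lambda=\{V_s,\log F\}.$$

By (3.5) and (5.2), $\Lambda\preceq\omega$. By (3.7), $\partial_s\Lambda\preceq\varepsilon\mathfrak m_s+\varepsilon^2I_0$, so $[\sigma\partial_s\Lambda]\lesssim\varepsilon$.

Componentwise,

$$\Lambda+w=\nabla_x\tilde X_s\cdot\nabla_w\log F+\varepsilon^2\nabla_wh-\varepsilon^2\nabla_wX_s\cdot\nabla_xh .$$

Hence $[\Lambda+w]\lesssim\varepsilon$. Differentiating, and using (5.2) and (5.3), gives

$$\nabla_w(\Lambda+w)\preceq\varepsilon+\varepsilon^2\langle\sigma\rangle\big(I_0+\omega I_1+|\nabla_w\nabla_xh|\big)+\varepsilon^2|\nabla_w^2h|+\omega|\nabla_w^2q| .$$

By (5.1), (a) and (b), this has norm $O(d(\sigma))$.

(d) From (3.4) and (3.6),

$$\nabla_wq\preceq\varepsilon\Big(1+\int_s^t\mathfrak M_r\,dr\Big).$$

The function $\langle y\rangle a(y)$ lies in $L^2$ and has comparable values on unit balls. So the integrals of $a$ along lines are uniformly bounded. Therefore

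$$|\nabla_wq|\le Ce^{C|w|}\big(\varepsilon^{1/2}+\varepsilon\min(\sigma,|w|^{-1})\big).$$

For $|w|\le1$, choose $c_0$ small. For $1\le|w|\le3L^{2/3}$, the right side tends to zero with $\varepsilon$. ∎

### 5.2 Relative entropy

For fixed $\varepsilon$, the classical iteration along characteristics gives a unique local smooth solution of (VP). Its field lies in $C_tH^m$ for all $m$, with low frequencies controlled by Ampère's equation. The solution continues as long as $\|E^\varepsilon\|_{W^{2,\infty}}$ is bounded.

Put

$$\varphi=f^\varepsilon-f,\qquad\psi=g^\varepsilon-g,\qquad\mathcal E=E^\varepsilon-E .$$

These vanish at $t=0$. Fix $l\ge2$, and work on an interval $[0,t_1]\subset J$ on which

$$\|\mathcal E\|_{W^{l,\infty}}\le\varepsilon^8.\tag{5.4}$$

For the exact characteristics, (3.3) holds with $R$ replaced by $R+\varepsilon^{-2}\mathcal E+\mathcal E\cdot\nabla E$. For the ions, $R$ is replaced by $R+\varepsilon^{-2}\mathcal E$. The proofs of (3.5) and (3.9) use only sup norms, so they apply up to order $l$. In particular,

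$$|\partial_x^\alpha\partial_v^\beta f^\varepsilon|+|\partial_x^\alpha\partial_v^\beta g^\varepsilon|\lesssim\varepsilon^{-|\beta|}e^{-c|v|^2},\qquad|\alpha|+|\beta|\le l.\tag{5.5}$$

Along the approximate characteristics,

$$\varphi(t,x,w+u)=\int_0^t(\mathcal E\cdot\nabla_vf^\varepsilon)(s,X_s,V_s)\,ds.\tag{5.6}$$

Hence

$$|\varphi|+|\nabla_v\varphi|\lesssim\varepsilon^4e^{-c|v|^2},\qquad\|\rho_{f^\varepsilon}-1\|_\infty\lesssim\varepsilon^2,\tag{5.7}$$

where the last bound also uses $[h]\lesssim1$.

Let $\mathsf h(y,y_0)=y\log(y/y_0)-y+y_0$, and define

$$\mathcal H=\iint\mathsf h(f^\varepsilon,f)+\theta\iint\mathsf h(g^\varepsilon,g)+\frac{\varepsilon^2}2\int|\mathcal E|^2 .$$

We have $\mathsf h(y,y_0)\ge(\sqrt y-\sqrt{y_0})^2$. Together with the Gaussian upper bounds, this gives

$$\|e^{c|v|^2}(\varphi,\psi)\|_{L^2}+\varepsilon\|\mathcal E\|_2\lesssim\mathcal H^{1/2}.\tag{5.8}$$

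The field error satisfies

$$\varepsilon^2\partial_t\mathcal E=\mathbb Q(j_\varphi-\varepsilon j_\psi)-\varepsilon^2\mathcal A,\qquad\varepsilon^2\operatorname{div}\mathcal E=\rho_\psi-\rho_\varphi-\varepsilon^2P.\tag{5.9}$$

Along the exact flows, the derivatives of $\mathsf h(f^\varepsilon,f)$ and $\mathsf h(g^\varepsilon,g)$ are $\varphi\,\mathcal E\cdot\nabla_v\log f$ and $-\varepsilon\psi\,\mathcal E\cdot\nabla_v\log g$. Use $\nabla_v\log f=u-v+\varepsilon^2\nabla_wh$ and (3.9). The current terms cancel, leaving

$$\dot{\mathcal H}=\int\rho_\varphi\,u\cdot\mathcal E+\varepsilon^2\iint\varphi\,\mathcal E\cdot\nabla_wh-\varepsilon^2\int\mathcal A\cdot\mathcal E+O(\varepsilon^2\mathcal H).$$

The second term is $O(\varepsilon L\mathcal H)$, by Lemma 9(a). In the first term, eliminate $\rho_\varphi$ by (5.9). Since $\mathcal E$ is a gradient,

$$\Big|\int(\operatorname{div}\mathcal E)\,u\cdot\mathcal E\Big|\lesssim\|\nabla u\|_\infty\|\mathcal E\|_2^2 .$$

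Therefore

$$\dot{\mathcal H}\le C\varepsilon L\,\mathcal H+C\big(\|\rho_\psi\|_2+\varepsilon^N\big)\mathcal H^{1/2}.\tag{5.10}$$

### 5.3 The ion density is small

Let $\gamma=\gamma_0\varepsilon L$ with $\gamma_0\ge\max(1,6/c_0)$. Set

$$\|\Phi\|_\gamma^2=\int_0^{t_1}e^{-2\gamma t}\|\Phi\|_2^2\,dt,\qquad\mathcal Y^2=\int_0^{t_1}e^{-2\gamma t}\mathcal H\,dt .$$

Note that $\varepsilon\|\mathcal E\|_\gamma\lesssim\mathcal Y$.

**Proposition 10.** With $C$ independent of $\gamma_0$,

$$\|\rho_\psi\|_\gamma\le C(\varepsilon L\,\mathcal Y+\varepsilon^N).$$

**Proof.** Define $r_e$ and $r_i$ by

$$\rho_\varphi=\int_0^t\!\!\int\mathcal E(s,x-\sigma\eta)\cdot\nabla\mu(\eta)\,d\eta\,ds+r_e,$$

$$\rho_\psi=-\varepsilon\int_0^t\!\!\int\mathcal E(s,x-\varepsilon\sigma\eta)\cdot\nabla\mu_\theta(\eta)\,d\eta\,ds+r_i .$$

We claim that

$$\|r_e\|_\gamma+\|r_i\|_\gamma\lesssim\varepsilon L\,\mathcal Y.\tag{5.11}$$

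*Step 1: negligible terms.* Cauchy–Schwarz, conservation of phase volume and $\langle V_s\rangle\simeq\langle w\rangle$ give

$$\Big\|\int|\mathcal E(s,X_s)|e^{-c|w|^2}dw\Big\|_{L^2_x}\lesssim\|\mathcal E(s)\|_2 .$$

So (5.7) lets us replace $\nabla_vf^\varepsilon$ by $\nabla_vf=F\Lambda$ in (5.6), with error $O(\varepsilon^3\|\mathcal E\|_\gamma)$.

Let $\chi$ be a smooth cutoff with bounded derivatives, equal to $1$ for $|w|\le L^{2/3}$ and supported in $|w|\le2L^{2/3}$. In both the true and the free response, the part containing $1-\chi$ is smaller than any power of $\varepsilon$ times $\|\mathcal E\|_\gamma$. The part with $\sigma\ge c_0/(2\varepsilon)$ is bounded by

$$C\varepsilon^{-1}e^{-\gamma c_0/(2\varepsilon)}\|\mathcal E\|_\gamma\le C\varepsilon^2\|\mathcal E\|_\gamma .$$

*Step 2: straightening.* Let $\sigma\le c_0/\varepsilon$. By Lemma 9(b) and (d), the map $w\mapsto\eta=w+q$ is a diffeomorphism on $|w|<3L^{2/3}$, and its image contains the support of $\chi$.

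The difference of the two truncated velocity integrals is therefore $\int\mathcal E(s,x-\sigma\eta)\cdot\mathcal K\,d\eta$. The kernel $\mathcal K(t,s,x,\eta)$ is compactly supported in $\eta$, and at $\eta=w+q$ it is given by

$$\mathcal K=\chi F\Lambda\Big(\frac1{\det(I+\nabla_wq)}-1\Big)+\chi(F\Lambda-\nabla\mu)+(\chi\nabla\mu)(w)-(\chi\nabla\mu)(w+q).$$

We estimate it with Lemma 9 and the identities

$$
\begin{gathered}
F\Lambda-\nabla\mu=F(\Lambda+w)-w(F-\mu),\\
\nabla_w(F-\mu)=-w(F-\mu)+\varepsilon^2F\nabla_wh,\qquad
\partial_s|_\eta=\partial_s|_w-\partial_sq\cdot\nabla_\eta .
\end{gathered}
$$

The derivative $\nabla_w^2q$ appears only when multiplied by $\Lambda\preceq\omega$. We obtain

$$\sup_x\big\|\langle\eta\rangle^3\big(|\mathcal K|+|\nabla_\eta\mathcal K|+\sigma|\partial_s\mathcal K|\big)\big\|_{L^2(d\eta)}\lesssim d(\sigma).\tag{5.12}$$

For any kernel $\mathcal K'$, Cauchy–Schwarz gives

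$$\Big\|\int\Psi(x-\sigma\eta)\,\mathcal K'(x,\eta)\,d\eta\Big\|_{L^2_x}\lesssim\|\Psi\|_2\sup_x\|\langle\eta\rangle^2\mathcal K'\|_{L^2(d\eta)}.\tag{5.13}$$

In particular, the times $\sigma\le2\varepsilon$ contribute $O(\varepsilon^2\|\mathcal E\|_\gamma)$.

*Step 3: the gain.* It remains to estimate

$$\int_0^t\!\!\int\mathcal E(s,y)\cdot\kappa(\sigma)\,\sigma^{-3}\,\mathcal K\Big(t,s,x,\frac{x-y}\sigma\Big)\,dy\,ds.\tag{5.14}$$

Here $\kappa$ is a cutoff supported in $[\varepsilon,c_0/\varepsilon]$, equal to $1$ on $[2\varepsilon,c_0/(2\varepsilon)]$, with $|\kappa'|\lesssim1/\sigma$.

The electron momentum equation is

$$\partial_tj_\varphi+\operatorname{div}\Pi_\varphi=-\rho_{f^\varepsilon}\mathcal E-\rho_\varphi E .$$

Combine it with $\partial_t\rho_\varphi=-\operatorname{div}j_\varphi$ and $\partial_tu=-E+\varepsilon^2R$. This gives

$$\mathcal E=\partial_t\Psi_0+\operatorname{div}\Psi_1+\Psi_2,$$

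where

$$
\begin{gathered}
\Psi_0=u\rho_\varphi-j_\varphi,\qquad\Psi_1=u\otimes j_\varphi-\Pi_\varphi,\\
\Psi_2=-j_\varphi\cdot\nabla u-(\rho_{f^\varepsilon}-1)\mathcal E-\varepsilon^2R\rho_\varphi .
\end{gathered}
$$

By (5.7) and (5.8),

$$\|\Psi_0\|_2+\|\Psi_1\|_2\lesssim\mathcal H^{1/2},\qquad\|\Psi_2\|_2\lesssim\big(\varepsilon+\varepsilon^2\|b(t)\|_2\big)\mathcal H^{1/2}.$$

Insert this decomposition in (5.14), and integrate by parts in $s$ and $y$. There are no boundary terms, since $\Psi_0(0)=0$. By (5.12), a derivative of the kernel in $s$ or $y$ costs $1/\sigma$. By (5.13) and Young's inequality, the terms $\Psi_0$ and $\Psi_1$ contribute at most

$$C\mathcal Y\int_\varepsilon^{c_0/\varepsilon}\frac{d(\sigma)}\sigma\,d\sigma\lesssim\varepsilon L\,\mathcal Y .$$

The term $\Psi_2$ contributes at most

$$C\big(\varepsilon\|d\|_{L^1(J)}+\varepsilon^2\|d\|_{L^2(J)}\|b\|_{L^2_{t,x}}\big)\mathcal Y\lesssim\varepsilon L\,\mathcal Y .$$

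This proves (5.11) for $r_e$.

*Step 4: the ions.* Along the approximate ion characteristics,

$$\psi=-\varepsilon\int_0^t(\mathcal E\cdot\nabla_vg^\varepsilon)(s,X_s,V_s)\,ds .$$

By (3.9), $X_s=x-\varepsilon\sigma(v+q_i)$ with $q_i,\nabla_vq_i\preceq\varepsilon^2$. Also

$$\nabla_vg^\varepsilon(s,X_s,V_s)=\nabla\mu_\theta(v)+O(\varepsilon^2e^{-c|v|^2}).$$

The same velocity cutoff and change of variables now give a kernel $O(\varepsilon^2e^{-c|\eta|^2})$ for all $\sigma$. Hence $\|r_i\|_\gamma\lesssim\varepsilon^2\|\mathcal E\|_\gamma$, which completes (5.11).

*Step 5: conclusion.* The two free responses are $|k|^{-2}K\operatorname{div}\mathcal E$ and $-|k|^{-2}K_i\operatorname{div}\mathcal E$. For each $k\neq0$, Poisson's equation in (5.9) is therefore the Volterra equation

$$|k|^{-2}D\operatorname{div}\mathcal E=r_i-r_e-\varepsilon^2P .$$

Solving it gives, on $[0,t_1]$,

$$\rho_\psi=r_i-\frac{K_i}D\,(r_i-r_e-\varepsilon^2P).$$

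Lemma 5 and (5.11) finish the proof. ∎

### 5.4 End of the proof

Multiply (5.10) by $e^{-2\gamma t}$, integrate, and apply Proposition 10. This gives

$$e^{-2\gamma t_1}\mathcal H(t_1)+2\gamma\mathcal Y^2\le C_1\varepsilon L\,\mathcal Y^2+C\varepsilon^{N-1/2}\mathcal Y .$$

The constant $C_1$ is independent of $N$ and $\gamma_0$. Fix $\gamma_0\ge C_1$. As long as (5.4) holds,

$$\mathcal H(t)\le C\varepsilon^{2N-2-2\gamma_0T}.\tag{5.15}$$

By (5.5) and Poisson's equation, $\|\operatorname{div}\mathcal E\|_{W^{l,\infty}}\lesssim\varepsilon^{-2}$. Elliptic regularity gives

$$\|\mathcal E\|_{C^{l,1/2}}\lesssim\varepsilon^{-2}+\|\mathcal E\|_2 .$$

Also $\|\rho_\psi\|_{W^{l,\infty}}\lesssim1$. Now choose $N$ large, and interpolate these bounds with (5.8) and (5.15). We obtain

$$\|\mathcal E\|_{L^2\cap W^{l,\infty}}+\|\rho_\psi\|_{L^2\cap W^{l-1,\infty}}\le\varepsilon^9 .$$

This improves (5.4). Hence the solution exists, and the estimate holds, on all of $J$. Since $l$ is arbitrary, Proposition 8(ii) gives (1.2).

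Finally, (3.1) gives

$$\varepsilon^{-2}E^\varepsilon=R-\varepsilon^2\partial_\tau^2E+\varepsilon^{-2}\mathcal E .$$

By (4.2), this converges in distributions to $-\nabla(n+|A|^2)$. Theorem 1 is proved. ∎

## 6. Collapse: proof of Theorem 3

Spherical symmetry persists by uniqueness, so $\mathbb Q(nA)=nA$. The quantities $H$ and $\|A\|_2$ are conserved. We use Merle's localized virial identity [15] with Liu's shrinking radius [12].

*Finite lifespan.* For $r>0$ put

$$\xi=\frac x{\langle x/r\rangle},\qquad\vartheta=\frac{|\xi|^2}{r^2},\qquad Y(\tau,r)=-\int\xi\cdot\Big(2\operatorname{Im}\sum_j\bar A_j\nabla A_j+n\nu\Big).$$

Direct calculation gives

$$0\le\nabla\xi\le I,\qquad\vartheta\le3-\operatorname{div}\xi\le6\vartheta,\qquad|\partial_r\xi|\le\vartheta^{1/2}.$$

Local conservation of momentum yields

$$
\begin{aligned}
\partial_\tau Y={}&-3H+\operatorname{Re}\sum_j\int\nabla\bar A_j\cdot(9I-6\nabla\xi)\nabla A_j+\int\nu\cdot\Big(\frac{3+\operatorname{div}\xi}2I-\nabla\xi\Big)\nu\\
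&+\int(3-\operatorname{div}\xi)\big(\tfrac12n^2+n|A|^2\big)+\tfrac32\int|A|^2\Delta\operatorname{div}\xi .
\end{aligned}
$$

We have $\frac12n^2+n|A|^2\ge\frac14n^2-|A|^4$. Since $|A|$ is radial, $\||x|A\|_\infty^2\lesssim\|A\|_2\|\nabla A\|_2$. Hence $\int\vartheta|A|^4\lesssim r^{-2}\|\nabla A\|_2$.

Set $\mathcal D=\|\nabla A\|_2^2+\|\nu\|_2^2+\int\vartheta n^2$. We obtain

$$\partial_\tau Y\ge3|H|+\tfrac14\mathcal D-C(r^{-2}+r^{-4}),\qquad\max\big(|Y|/r,\ |\partial_rY|\big)\le\mathcal D+C .$$

Suppose the solution is global. For a large fixed $r_0$, the first inequality gives $Y(\tau_0,r_0)\to\infty$ as $\tau_0\to\infty$. On the other hand, along $r=r_0-(\tau-\tau_0)/20$ the two inequalities give

$$\frac d{d\tau}(r^4Y)\ge-C(r_0).$$

Since $r^4Y\to0$ as $r\to0$, the quantity $Y(\tau_0,r_0)$ is bounded above independently of $\tau_0$. This contradiction shows that $T_*<\infty$.

*Unboundedness of the field.* Suppose that $\|A\|_\infty$ is bounded on $[0,T_*)$. Conservation of $H$ then bounds $\|n\|_2$. Put

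$$y_m=1+\|\partial_\tau A\|_{H^{m-1}}+\|(n,\nu)\|_{H^m}.$$

The equation gives $\|A\|_{H^2}\lesssim y_1$. The energy estimates for $\partial_\tau A$ and $(n,\nu)$ give $y_1'\lesssim y_1$, so $y_1$ is bounded.

It follows that $n\,\partial_\tau A\in L^\infty_\tau L^{6/5}$ and $A\,\partial_\tau n\in L^\infty_\tau L^2$. The Strichartz estimates give $\partial_\tau A\in L^2_\tau L^6$. The next energy estimates are

$$y_2'\lesssim(1+\|\partial_\tau A\|_6)\,y_2,\qquad y_3'\le C(y_2)\,y_3 .$$

Thus $\|A\|_{H^4}+\|(n,\nu)\|_{H^3}$ stays bounded, which contradicts Lemma 4.

*Transfer to (VP).* Choose $0<\tau_1<T<T_*$ with $\|A(\tau_1)\|_\infty>M$. For any $A\in\mathbb C^3$,

$$\max_{\phi\in\mathbb R}|2\operatorname{Re}(Ae^{-i\phi})|\ge\sqrt2\,|A| .$$

One period of the fast phase has length $2\pi\varepsilon^2$ in $\tau$. Theorems 1 and 2, applied over one such period starting at $\tau_1$, give the stated lower bound. ∎
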